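# Power-free values of discriminants of hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Poonen's arithmetic Bertini conjecture up to a bounded number of points, in every dimension and without the *abc* conjecture. For a regular projective scheme over $\mathbb Z$, the hypersurface sections of large degree are regular with the predicted density at all primes up to a fixed power of the discriminant. The exponent, and the number of non-regular points that can remain, depend only on the dimension.

We also show that these discriminants are $k$-free with the expected density, and often have at most $k$ prime factors, where $k$ depends only on the dimension.

Finally, we show that $\gg X^c$ quadratic fields of absolute discriminant less than $X$ have an unramified $A_d$-extension, with $c>0$ independent of $d$.

## 1. Introduction

Bhargava, Shankar, and Wang [3] showed that a positive proportion of integral binary forms of any given degree have squarefree discriminant, and they established Poonen's arithmetic Bertini conjecture for $\mathbb P^1_{\mathbb Z}$. Their proof rests on the invariant theory of pairs of symmetric matrices. In this article we give a method that applies to hypersurfaces of every dimension.

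Let $\mathcal X\subset\mathbb P^r_{\mathbb Z}$ be a regular closed subscheme, flat over $\mathbb Z$, whose generic fiber is geometrically irreducible of dimension $n\ge1$ and degree $\delta$. Write $V_d$ for the space of forms of degree $d$ on $\mathbb P^r$, and put $N=\dim V_d$. A form $f\in V_d(\mathbb Z)$ cuts out a section $\mathcal X_f\subset\mathcal X$, which we call *regular* at a closed point $P$ if $f\notin\mathfrak m_P^2$. For $d\geq2$, the forms whose section is singular in characteristic zero are the zeros of a primitive, geometrically irreducible polynomial $\Delta$, the *discriminant*. Its degree is $(n+1)\delta d^n+O(d^{n-1})$; see [8]. Densities are taken with respect to the height $H(f)$, the largest absolute value of a coefficient.

Poonen [17, §5] conjectured that the density of everywhere regular sections tends to $\zeta_{\mathcal X}(n+2)^{-1}$ as $d\to\infty$. He derived this from the *abc* conjecture, using boxes with very unequal sides. Unconditionally, congruences and the geometric sieve [2] control the primes up to about $H(f)$, that is, up to about $|\Delta(f)|^{1/\deg\Delta}$. This leaves room for a number of non-regular points of order $d^n$. Wang [19], in a setting where $d$ grows with the height, likewise reaches primes up to a power of the height.

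Let $\beta_d(p)$ be the density of forms whose section is regular at every point above $p$. Our main result is as follows.

**Theorem 1.** *For each $n\ge1$ there is a constant $C_n$ such that the following hold for every $\mathcal X$ of relative dimension $n$ and every $d$ that is sufficiently large in terms of $\mathcal X$.*

*(a) The forms $f\in V_d(\mathbb Z)$ for which $\mathcal X_f$ is regular at all points of residue characteristic at most $|\Delta(f)|^{1/C_n}$ have density $\beta_d=\prod_p\beta_d(p)$. Moreover, $\beta_d\to\zeta_{\mathcal X}(n+2)^{-1}$ as $d\to\infty$.*

*(b) For all these forms outside a set of density zero, $\mathcal X_f$ is regular away from at most $C_n$ closed points, each of which is an ordinary double point of its fiber.*

The same constant governs the power-free values of $\Delta$.

**Theorem 2.** *Let $\mathcal X$ and $d$ be as in Theorem 1, and let $k\ge C_n$. The forms $f$ for which $\Delta(f)$ is $k$-free have density $\prod_p\alpha_{d,k}(p)$, where $\alpha_{d,k}(p)$ is the density of forms with $p^k\nmid\Delta(f)$.*

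The general theorem of Lapkova and Xiao [14] requires $k\ge(3\deg\Delta+1)/4$, which is of order $d^n$. The recent advance [16] concerns polynomials in one variable and the exponent $k=\deg-2$.

**Theorem 3.** *Let $\mathcal X$ and $d$ be as in Theorem 1. There are $\gg X^N/\log X$ forms with $H(f)\le X$ for which $\Delta(f)$ is nonzero and has at most $C_n$ prime factors. These are counted with multiplicity, omitting any primes that divide every value of $\Delta$.*

For $\mathcal X=\mathbb P^n_{\mathbb Z}$, Theorems 2 and 3 hold for every $d\ge2$, the density in Theorem 2 is positive, and no prime is omitted in Theorem 3. Thus in every degree, the hypersurfaces with at most $C_n$ primes of bad reduction are Zariski dense. Earlier results on almost prime discriminants include those of Taniguchi and Thorne [18] for cubic and quartic fields, and the bound of $2d-3$ distinct prime factors for monic polynomials of degree $d$ in [1].

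Combining our estimates with [3] gives an application to number fields.

**Theorem 4.** *There is an absolute constant $c>0$ such that, for each $d\ge3$, there are $\gg X^c$ real (resp., imaginary) quadratic fields of absolute discriminant less than $X$ that have an everywhere unramified $A_d$-extension.*

The previous exponent, due to Kedlaya [12], is $1/(d-1)$, so Theorem 4 improves on it for large $d$. The paper [3] counts the extensions, without controlling how many of them share a base field.

All four theorems come from the two estimates below. Let $\mathcal W_p$ be the set of $f\in V_d(\mathbb Z)$ such that $p^2\mid\Delta(f)$ or $\mathcal X_f$ fails to be regular at some point above $p$. Let $\rho(q)$ be the density of forms with $q\mid\Delta(f)$.

**Theorem 5.** *For each $n\ge1$ there are constants $c_n,\eta_n>0$ with the following property. Let $d$ be sufficiently large in terms of $\mathcal X$, and put $Q=X^{c_n\delta d^n}$. Then for $M\ge1$ and any fixed box $\mathcal B\subset[-1,1]^N$,*

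$$\text{(a)}\qquad \#\bigcup_{M<p\le Q}\{f\in\mathcal W_p: H(f)\le X\}=O\Bigl(\frac{X^N}{M}+X^{N-\eta_n}\Bigr);$$

$$\text{(b)}\qquad \sum_{q\le Q}\mu^2(q)\,\Bigl|\#\{f\in X\mathcal B\cap V_d(\mathbb Z): \Delta(f)\ne0,\ q\mid\Delta(f)\}-\rho(q)\operatorname{Vol}(X\mathcal B)\Bigr|=O(X^{N-\eta_n}).$$

These results fall short of Poonen's conjecture itself. We do not remove the last $C_n$ points, and we do not prove that a regular section exists. Our constant $C_n=(n+1)^{O(n^2)}$ is large, and for $\mathbb P^1_{\mathbb Z}$ the results of [3] are stronger than Theorems 1 and 2.

## 2. Outline of proof

The forms that are singular at a prescribed point modulo each prime dividing $q$ make up a lattice of index $q^{n+1}$. If this lattice has a short basis, its points can be counted by volume. The difficulty is to show that few forms lie in the remaining, skew, lattices.

### Sketch of the treatment of skew lattices

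Skewness produces an unusually short form $g$, of degree a small multiple of $d$, through the prescribed points. We replace $f$ by $f+gu$. The points can be recovered from $g$ and $f+gu$, since the two hypersurfaces are tangent there modulo the relevant primes. We show that the number of useful choices of $u$ exceeds the number of possible $g$ by a power of $X$, and this ratio is our saving.

Summing over the shortest vectors of skew lattices is a classical device; see, for example, Greaves [9]. The perturbation is modeled on Poonen's decoupling of derivatives [17, Lemma 2.6].

### Sketch of the treatment of tangency in characteristic zero

The recovery fails if $f$ and $g$ are already tangent at an algebraic point $\xi$. A tangent space computation, of the kind classically used for Severi varieties, shows that for general $f$ the conjugates of $\xi$ impose independent conditions in low degree. Hence $\xi$ is determined by a short list of traces, an idea we take from the counts of number fields in [6, 15]. So there are few such points of given height.

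On the other hand, each $\xi$ lies on few hypersurfaces of degree $d$. This is a lower bound for an arithmetic Hilbert function, in the spirit of Chardin and Philippon [5], and we prove it directly.

### Organization of the paper

Section 3 contains the algebraic preliminaries. We treat tangency in characteristic zero in §4 and skew lattices in §5. Theorems 1–5 are proved in §6, and the limit of $\beta_d$ is computed in the Appendix.

## 3. Singular and tangent hypersurfaces

### 3.1. Notation and constants

From here until the Appendix, $d$ is large in terms of $\mathcal X$, and $X$ is large in terms of both. Implied constants may depend on $\mathcal X$, $d$, and $\epsilon$. Put

$$A=(2n(n+2)+1)^n,\qquad e=\Bigl\lfloor\frac d{8(n+1)A}\Bigr\rfloor,\qquad e_0=\lfloor e/2\rfloor,$$

$$c_n=\frac1{16\,n!\,(20(n+1)A)^n},\qquad \eta_n=\frac1{4A},\qquad C_n=\frac{3(n+2)}{c_n}.$$

Let $I_j\subset V_j(\mathbb Z)$ be the saturated sublattice of forms vanishing on $\mathcal X$, and fix a complement $E_j$. Its rank is asymptotic to $\delta j^n/n!$.

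Fix integral linear forms $y_0,\dots,y_n$ without common zero on $\mathcal X_{\mathbb Q}$. They define a finite map $\pi$ from $\mathcal X_{\mathbb Q}$ to $\mathbb P^n$. Let $U\subset\mathcal X$ be the open subscheme where $y_0\ne0$ and $\pi$ is étale. We view forms as functions on $U$ by dividing by a power of $y_0$. Differentials are always taken along the fibers over $\operatorname{Spec}\mathbb Z$.

Let $S$ be the lattice of integral forms of degree $e_0$ in $y_0,\dots,y_n$. Our choice of constants gives

$$\operatorname{rank}S\ge8c_nd^n,\qquad \operatorname{rank}E_{e_0},\ \operatorname{rank}E_e\ge8c_n\delta d^n.\tag{1}$$

Using Jacobian minors, fix derivations $D_1,\dots,D_s$ of $\mathbb Z[x_0,\dots,x_r]$, homogeneous of a common degree $a\geq 0$, that are tangent to the affine cone over $\mathcal X_{\mathbb Q}$ and span its tangent spaces away from the vertex. If $\Delta(f)\ne0$, then the $D_jf$ have no common zero on $\mathcal X(\overline{\mathbb Q})$.

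The Koszul complex and Serre vanishing give the following fact.

**(N)** If $n+1$ rational forms have no common zero on $\mathcal X(\overline{\mathbb Q})$, then their multiples and $I_m$ span $V_m(\mathbb Q)$ as soon as $m$ exceeds the sum of their degrees by a constant depending only on $\mathcal X$.

For a lattice $\Gamma$ of forms, write $\Gamma[t]$ for its set of elements of height at most $t$. If $\lambda_1\le\dots\le\lambda_{\max}$ are its successive minima, then [4]

$$|\Gamma[t]|\asymp\prod_i\max(1,t/\lambda_i),\qquad \prod_i\lambda_i\asymp\det\Gamma.\tag{2}$$

Also, $\Gamma$ has a basis of height $O(\lambda_{\max})$, and its dual has a nonzero vector of norm $O(1/\lambda_{\max})$. We use freely that a fixed affine variety of dimension $j$ has $O(t^j)$ integral points of height at most $t$, for $t\geq1$.

### 3.2. The tangency locus

For $f\in V_d$ and $g\in V_e$ over a field, define

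$$\mathcal T(f,g)=\{P\in U: f(P)=g(P)=0,\ \ dg(P)\ne0,\ \ df(P)\wedge dg(P)=0\}.$$

This set is unchanged when a multiple of $g$ is added to $f$.

For a finite set $F\subset U(\overline{\mathbb Q})$, let $h_j(F)$ be the dimension of the space of functions on $F$ induced by $V_j$. If this space is the same for $j$ and $j+1$, it is stable under multiplication by the coordinates, and so contains every function on $F$. Hence

$$h_{j+1}(F)\ge\min(|F|,\,h_j(F)+1).\tag{3}$$

**Lemma 3.1.** *Work over $\overline{\mathbb Q}$.*

*(a) For $f$ outside a proper subvariety of $V_d$, every set $\mathcal T(f,g)$ is finite and imposes independent conditions on $V_e$.*

*(b) For $f$ outside a subvariety of codimension at least $2$, every set $\mathcal T(f,g)$ is finite.*

**Proof:** Fix $k,j\geq1$. Consider the constructible set of tuples $(f,g,P_1,\dots,P_k)$ in which the $P_i$ are distinct points of $\mathcal T(f,g)$, forming a set $F$ with $h_d(F)-h_e(F)\ge j$. Partition it into smooth pieces. At a given tuple, write $df(P_i)=\lambda_i\,dg(P_i)$. Differentiating the equations $f(P_i)=g(P_i)=0$ shows that every tangent vector to a piece satisfies
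$$\dot f(P_i)=\lambda_i\,\dot g(P_i)\qquad(1\le i\le k).$$
Thus $\dot f$ lies in a subspace of $V_d$ of codimension at least $h_d(F)-h_e(F)\ge j$. By generic smoothness, the forms $f$ that occur lie in a subvariety of codimension at least $j$.

If $\mathcal T(f,g)$ violates (a), it contains a set $F$ with $h_e(F)<|F|\le\dim V_e+1$. By (3), we may take $j=1$. If $\mathcal T(f,g)$ is infinite, choose a subset $F$ of size $\dim V_e+2$. Since $d\ge e+2$, we may then take $j=2$. $\square$

### 3.3. Nodal and degenerate primes

A general singular section has exactly one singular point, which is an ordinary double point [10] and lies in $U$. Combine this with Lemma 3.1(b) and spread out. We obtain a closed subscheme $\mathcal E\subset\{\Delta=0\}$, with generic fiber of codimension at least $2$ in $V_d$, and an integer $p_0>\deg\Delta+d$, such that for $p>p_0$:

- the fiber $\mathcal X_{\mathbb F_p}$ is smooth and geometrically integral, $\pi$ is finite flat on it, and the $D_j$ span the tangent spaces of its cone;
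- a form $f\in V_d(\mathbb F_p)$ has a singular section if and only if $\Delta(f)=0$;
- if $\Delta(f)=0$ and $f\notin\mathcal E(\mathbb F_p)$, then $f$ is a smooth point of $\{\Delta=0\}$, the section has a single singular point, this is an ordinary double point in $U(\mathbb F_p)$, and $\mathcal T(f,g)$ is finite for all $g\in V_e(\overline{\mathbb F}_p)$.

We enlarge $p_0$ when finitely many further primes must be avoided.

Let $f$ be integral, and let $p\mid\Delta(f)$. Call $p$ *degenerate* for $f$ if $p\le p_0$ or $f\bmod p\in\mathcal E(\mathbb F_p)$. Otherwise call $p$ *nodal*, and call the singular point the *node* of $f$ above $p$.

The forms for which $p$ is degenerate have density $O(p^{-2})$. By the geometric sieve [2, Theorem 3.3], only $O(X^N/M+X^{N-1})$ forms of height at most $X$ have a degenerate prime exceeding $M$. A squarefree integer exceeding $y$ has either a prime factor exceeding $y$ or a divisor in $(y,y^2]$. Hence, for $1\leq y\le X^{1/2}$,

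$$\#\{f: H(f)\le X,\ \text{the degenerate primes of } f \text{ have product}>y\}\ll X^{N+\epsilon}/y.\tag{4}$$

A *cluster* $Z$ of *modulus* $q$ consists of a squarefree integer $q$ with all prime factors greater than $p_0$, and a point $P_p\in U(\mathbb F_p)$ for each $p\mid q$.

### 3.4. Forms vanishing to high order at nodes

The next lemma is what makes our constants independent of $\mathcal X$.

**Lemma 3.2.** *There is a constant $\kappa$, depending on $\mathcal X$ but not on $d$, with the following property. Let $2\le\nu\le d$, let $H(f)\le X$ with $\Delta(f)\ne0$, and let $g_0\in E_{e_0}[X]$ be nonzero. Suppose that $Z$ is a cluster of nodes of $f$, of modulus $q$, and that $g_0$ vanishes to order at least $\nu^2$ on the fiber at each point of $Z$. Then $q^{\nu-1}\ll X^{\kappa d^n}$.*

**Proof:** Let $G$ be the norm of $g_0$ along $\pi$, multiplied by a fixed integer to clear denominators. It is a nonzero form in $y_0,\dots,y_n$ of degree $\delta e_0$ and height $O(X^\delta)$. The primes dividing its content have product $O(X^\delta)$, and we discard them.

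Let $G_1$ be the product of the distinct primitive irreducible factors of $G$, so that $H(G_1)\ll X^\delta$. The form $G$ vanishes to order at least $\nu^2$ on the fiber at each remaining point $P$. So one of two things happens at $P$:

1. some irreducible factor through $P$ divides $G$ at least $\nu$ times, whence $G\in\mathfrak m_P^\nu$;
2. $G_1$ vanishes to order at least $\nu$ on the fiber at $P$.

For the points of the first kind, choose bounded integral combinations $F_1,\dots,F_n$ of the $D_jf$ so that $G,F_1,\dots,F_n$ have no common zero on $\mathcal X(\overline{\mathbb Q})$. These $n+1$ forms vanish in the ring $\mathcal O_{\mathcal X,P}/(F_1,\dots,F_n,\mathfrak m_P^\nu)$. It has length at least $\nu$, because $\dim\mathcal O_{\mathcal X,P}=n+1$ and $F_i\in\mathfrak m_P$.

For the points of the second kind, choose a bounded integral combination $G_2$ of the partial derivatives of $G_1$ that is coprime to $G_1$. Then choose combinations $F_1,\dots,F_{n-1}$ of the $D_jf$ so that again there is no common zero. These $n+1$ forms vanish in $\mathcal O_{\mathcal X,P}/(p,F_1,\dots,F_{n-1},\mathfrak m_P^{\nu-1})$, which has length at least $\nu-1$.

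In either case take $m=(n+2)\delta d$. By (N), the multiples of the $n+1$ forms and $I_m$ generate a sublattice of $V_m(\mathbb Z)$ of finite index. This index is $O(X^{\delta\operatorname{rank}E_m})$. Since $m\ge\nu$, the quotient by this sublattice surjects onto the product of the finite rings attached to the points of that kind. As $\operatorname{rank}E_m$ is at most $d^n$ times a constant depending only on $\mathcal X$, the lemma follows. $\square$

## 4. A bound on the number of hypersurfaces with a small tangent hypersurface

**Theorem 4.1.** *There are $O(X^{N-1/(2A)})$ forms $f\in V_d(\mathbb Z)$ with $H(f)\le X$ such that $\mathcal T(f,g)(\overline{\mathbb Q})\ne\emptyset$ for some $g\in V_e(\mathbb Z)$ with $H(g)\le X^{1/2}$.*

Call a closed point $\xi$ of $U_{\mathbb Q}$ *independent* if its conjugates impose independent conditions on $V_e$. Its degree $k$ is then at most $\dim V_e$.

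Let $K$ be its residue field, with different $\mathfrak d$. Normalize the coordinates $\xi_i\in K$ by $y_0(\xi)=1$, and let $\mathfrak a$ be the fractional ideal they generate. For each embedding $\sigma:K\to\mathbb C$ put $|\xi|_\sigma=\max_i|\sigma\xi_i|$. The relative height of $\xi$ is
$$Y(\xi)=\mathrm N(\mathfrak a)^{-1}\prod_\sigma|\xi|_\sigma\ \geq1.$$

### 4.1. The number of independent points

**Lemma 4.2.** *There are $O(Y^{(n+1)(2e+1)})$ independent points with $Y(\xi)\le Y$.*

**Proof:** Fix the degree $k$. By Minkowski's theorem there is a nonzero $\theta\in\mathfrak a^{-(2e+1)}\mathfrak d^{-1}$ with $|\sigma\theta|\ll|\xi|_\sigma^{-(2e+1)}Y^{(2e+1)/k}$ for all $\sigma$. Then
$$w(F)=\operatorname{Tr}_{K/\mathbb Q}(\theta F(\xi))$$
is an integral linear functional on $V_{2e+1}$ of height $O(Y^{(2e+1)/k})$. It is a linear combination of $k$ evaluations at points of $U$, so it lies on a fixed variety of dimension at most $(n+1)k$. Hence there are $O(Y^{(n+1)(2e+1)})$ possibilities for $w$.

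The functional $w$ determines $\xi$. Indeed, by independence, a form $F\in V_{e+1}$ satisfies $w(FV_e)=0$ exactly when it vanishes on the conjugates of $\xi$. By (3), these forms have no further common zero in $U$. $\square$

### 4.2. The number of hypersurfaces through a point of tangency

Let $\xi$ be independent. For $j\ge e$, evaluation at $\xi$ maps $V_j(\mathbb Z)$ onto a full lattice $L_j\subset K$. It maps the unit cube of $V_j(\mathbb R)$ onto a convex body $B_j\subset K\otimes\mathbb R$. Put $m=(n+2)d$.

**Lemma 4.3.** *We have $\operatorname{Vol}(B_m)/\operatorname{covol}(L_m)\gg Y(\xi)^{m-e}$.*

**Proof:** Consider the linear forms $\ell_t=\sum_it^ix_i$ for $0\le t\le kr$. Any $r+1$ of them are independent. So for each place $v$ of $\mathbb Q$, one of them satisfies $|\ell_t(\xi)|_{v'}\ge b_v\max_i|\xi_i|_{v'}$ at all places $v'\mid v$ of $K$. Here the constants $b_v>0$ do not depend on $\xi$, and almost all of them equal $1$.

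Multiplying $V_e$ by $\ell_t^{m-e}$ at each place gives
$$\operatorname{covol}(L_m)\ll \mathrm N(\mathfrak a)^{m-e}\operatorname{covol}(L_e),\qquad \operatorname{Vol}(B_m)\gg\prod_\sigma|\xi|_\sigma^{m-e}\cdot\operatorname{Vol}(B_e).$$
Finally $\operatorname{Vol}(B_e)\gg\operatorname{covol}(L_e)$, since $B_e$ contains $k$ independent vectors of $L_e$. $\square$

**Lemma 4.4.** *Let $\xi$ be independent. Suppose that $\xi\in\mathcal T(f,g)$ for some integral forms with $\Delta(f)\ne0$, $H(f)\le X$, and $H(g)\le X^{1/2}$. Then the number of integral forms of degree $d$ and height at most $X$ that vanish at $\xi$ is*
$$O\bigl(X^N(X^{1/2}Y(\xi)^{d-2e})^{-1/A}\bigr).$$

**Proof:** We first show that forms of degree $m$ take many values at $\xi$. There is $\lambda\in K^\times$ with $D_jf(\xi)=\lambda D_jg(\xi)$ for all $j$. By (N), the space $V_m(\mathbb Q)$ has a basis $w_1,w_2,\dots$ consisting of fixed elements of $I_m$ and monomial multiples of the $D_jf$. These forms have height $O(X)$. Their values at $\xi$ lie in the ideal $L'=\lambda\mathfrak a^{m-d+e}$. For a suitable constant $C$, any combination of these values with coefficients in $[-1,1]$ lies in
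$$B'=\{z\in K\otimes\mathbb R:|\sigma z|\le CX^{1/2}|\sigma\lambda|\,|\xi|_\sigma^{m-d+e}\text{ for all }\sigma\}.$$
The norm of $\lambda$ cancels in the ratio
$$\operatorname{Vol}(B')/\operatorname{covol}(L')\ll X^{k/2}Y(\xi)^{m-d+e}.$$

Take any $F\in V_m(\mathbb Z)$ and any $F'\in V_m(\mathbb R)$ of height at most $X$. Write $F-F'=\sum\tau_iw_i$, and put $F''=F-\sum\lfloor\tau_i\rfloor w_i$. Then $F''$ is integral of height $O(X)$, and
$$F''(\xi)\in F(\xi)+L',\qquad F''(\xi)\in F'(\xi)+B'.$$
So within each coset of $L_m\cap L'$ in $L_m$, the translates of $B'$ by the values $F''(\xi)$ cover $XB_m$. By Lemma 4.3, the number of these values is at least
$$[L_m:L_m\cap L']\,\frac{\operatorname{Vol}(XB_m)}{\operatorname{Vol}(B')}\ \ge\ \frac{\operatorname{Vol}(XB_m)}{\operatorname{covol}(L_m)}\cdot\frac{\operatorname{covol}(L')}{\operatorname{Vol}(B')}\ \gg\ X^{k/2}Y(\xi)^{d-2e}.\tag{5}$$

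We now descend to degree $d$. Put $t_i=y_i/y_0$ for $1\leq i\leq n$, and $b=\lceil d/(2n)\rceil$. Since $\pi$ is finite, there is $j_0=j_0(\mathcal X)$ such that the functions in $V_m(\mathbb Q)$ are spanned by products of elements of $V_{j_0}$ with monomials in $t$ of degree at most $m$. Each such monomial is $t^{b\gamma}$ times a monomial of degree at most $d/2$, where $\gamma\in\{0,\dots,2n(n+2)\}^n$. There are $A$ vectors $\gamma$.

We may assume $d\ge2j_0$. So for a fixed integer $C'\neq0$, every $F''$ satisfies
$$C'F''=\sum_\gamma t^{b\gamma}F_\gamma\quad\text{on }U,$$
with $F_\gamma\in V_d(\mathbb Z)$ of height $O(X)$. By (5), integral forms of degree $d$ and height $O(X)$ therefore take $\gg(X^{1/2}Y(\xi)^{d-2e})^{1/A}$ values at $\xi$. Choose one form for each value. Adding these to the forms counted in the lemma produces distinct forms of height $O(X)$, and the bound follows. $\square$

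**Proof of Theorem 4.1:** Discard the $O(X^{N-1})$ forms that have $\Delta(f)=0$ or lie on the subvariety of Lemma 3.1(a). Each remaining form to be counted vanishes at a point $\xi$ satisfying the hypotheses of Lemma 4.4. Summing over powers $Y$ of $2$ and using Lemma 4.2, we find that their number is
$$\ll X^{N-1/(2A)}\sum_YY^{(n+1)(2e+1)-(d-2e)/A}.$$
The sum converges, because $(n+1)(2e+1)\le3d/(8A)$ and $d-2e\ge d/2$. $\square$

## 5. A uniformity estimate for skew clusters

For a cluster $Z$ of modulus $q$, let $\Gamma(Z)\subset V_e(\mathbb Z)$ be the lattice of forms vanishing at its points. It has index $q$. Call $Z$ *round* if the largest successive minimum of $\Gamma(Z)$ is at most $X^{1/4}$, and *skew* otherwise.

**Theorem 5.1.** *There are $O(X^{N-1/(2A)})$ forms $f$ with $H(f)\le X$ that have a skew cluster of nodes of modulus at most $Q$.*

**Proof:** By Theorem 4.1, we may assume that $\Delta(f)\ne0$ and that $\mathcal T(f,g)(\overline{\mathbb Q})=\emptyset$ for every $g\in V_e(\mathbb Z)$ of height at most $X^{1/2}$. Choose a skew cluster $Z$ of nodes for each $f$.

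*Step 1: a short dual vector.* The dual of $\Gamma(Z)$ contains a nonzero vector $w$ of norm $O(X^{-1/4})$. There are integers $\alpha_p$ with
$$w(u)\equiv\sum_{p\mid q}\alpha_pu(P_p)/p\pmod{\mathbb Z}\qquad(u\in V_e(\mathbb Z)).$$
Remove from $Z$ the points at which $p\mid\alpha_p$, and keep the names $Z$ and $q$. Then, for integral $u$,
$$w(u)\in\mathbb Z\iff u\in\Gamma(Z).\tag{6}$$
Since $qw$ is integral and nonzero, $q\gg X^{1/4}$. Moreover, $w$ vanishes on $\Gamma(Z)[W]$, where $W$ is a small constant multiple of $X^{1/4}$.

*Step 2: a short form that is smooth at some point of $Z$.* Put $E=S$ if $q\le X^{c_nd^n}$, and $E=E_{e_0}$ otherwise. Let $g_0$ be a shortest nonzero element of $E$ vanishing on $Z$, and let $T=H(g_0)$. By (1) and Minkowski's theorem, $T\ll X^{1/8}$. Let $\mu\geq1$ be the least order of vanishing of $g_0$ on the fibers at the points of $Z$.

If $E=S$, then $\mu\le e_0$. Indeed, $q$ is too large to divide all the coefficients of $g_0$, and $\pi$ is étale on $Z$. In this case we differentiate using the operators $\partial/\partial y_i$.

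If $E=E_{e_0}$, fix $\nu$ with $\kappa/(\nu-1)<c_n$. Lemma 3.2 gives $\mu<\nu^2$. In this case we differentiate using the $D_j$. As $\nu$ does not depend on $d$, we may assume $e_0+a\nu^2\le e$ and $\nu^2\le d$.

In both cases, take suitable derivatives of $g_0$ of orders $\mu-1$ and $\mu$, and multiply by powers of $y_0$. This gives forms $g,v\in V_e(\mathbb Z)$ of height $O(T)$ with these properties:

- $g$ vanishes on $Z$;
- $v$ vanishes at the points of $Z$ where $dg=0$, but not on all of $Z$.

There are $O(1)$ possibilities for $g$ once $g_0$ is known. Write $Z=Z_1\sqcup Z_2$, where $Z_2$ consists of the points with $dg=0$. Put $\Gamma=\Gamma(Z)$ and $\Gamma_2=\Gamma(Z_2)$.

*Step 3: many perturbations.* We have $v\in\Gamma_2$, and $w(v)\ne0$ by (6). So for $H(v)\le t\le W$, the span of $\Gamma_2[t]$ is strictly larger than that of $\Gamma[t]$. Let $T_1$ be a large constant multiple of $T$. Then (2) gives
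$$\frac{|\Gamma_2[W]|}{|\Gamma[W]|}\gg\frac W{T}\cdot\frac{|\Gamma_2[T_1]|}{|\Gamma[T_1]|}.$$

Let $J$ be the number of elements of $E[2T]$ that vanish on $Z_2$. By the minimality of $T$ and (2), only $O(1)$ of them can take the same values on $Z$. After multiplication by $y_0^{e-e_0}$, they therefore represent $\gg J$ cosets of $\Gamma$ in $\Gamma_2$. Hence $|\Gamma_2[T_1]|\gg J\,|\Gamma[T_1]|$. Writing $J'=|\Gamma[W]|$, we conclude that
$$|\Gamma_2[W]|\gg X^{1/8}JJ'.\tag{7}$$

For $u\in\Gamma_2$ of height $O(W)$, set
$$\tilde f=f+y_0^{d-2e}gu.$$
Then $H(\tilde f)\ll X$. Since $\Delta(f)\neq0$, at least one of $u,2u,\dots,(1+\deg\Delta)u$ gives $\Delta(\tilde f)\ne0$. So by (7), there are $\gg X^{1/8}JJ'$ choices of $u$ with $\Delta(\tilde f)\ne0$.

*Step 4: recovering $f$.* Divide the forms $f$ into $O(X^\epsilon)$ classes according to $E$ and the dyadic ranges of $T$, $J$, and $J'$. Fix a class. We claim that each $\tilde f$ with $\Delta(\tilde f)\neq0$ arises from $O(X^\epsilon JJ')$ pairs $(f,u)$.

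At a point of $Z_2$, the product $gu$ vanishes to order at least $3$ on the fiber. That point is therefore still an ordinary double point of $\tilde f$, and its prime divides $\Delta(\tilde f)$. Each fiber has $O(1)$ isolated singular points, so there are $O(X^\epsilon)$ choices for $Z_2$. Given $Z_2$, there are $O(J)$ choices for $g_0$, and hence for $g$.

The points of $Z_1$ lie on $\mathcal T(\tilde f,g)=\mathcal T(f,g)$. This set is empty in characteristic zero, and it is finite modulo the primes of $Z_1$, since those are nodal for $f$. By Chevalley's theorem, its nonemptiness over any algebraically closed field is decided by which members of a fixed finite list of integral polynomials in $(\tilde f,g)$ vanish. So each prime of $Z_1$ divides a nonzero value of one of these polynomials. Those values are $X^{O(1)}$, and a finite tangency locus has $O(1)$ points. Thus there are $O(X^\epsilon)$ choices for $Z_1$.

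On $Z_1$ we have $d\tilde f=u\,dg$ with $dg\ne0$, and on $Z_2$ we have $u=0$. So $u$ is now determined modulo $\Gamma$, which leaves $O(J')$ choices. Finally, $\tilde f$, $g$, and $u$ determine $f$. This proves the claim.

There are $O(X^N)$ forms $\tilde f$. Comparing with Step 3, each class has $O(X^{N-1/8+\epsilon})$ members. As $A\ge7$, the theorem follows. $\square$

We also need to know that most clusters are round.

**Lemma 5.2.** *For $q\le Q$, there are $O(q^nX^{-1/8+\epsilon})$ skew clusters of modulus $q$.*

**Proof:** Let $b=\operatorname{rank}E_e$. If $Z$ is skew, the lattice $\Gamma(Z)\cap E_e$ has index $q$ in $E_e$ and largest minimum $\gg X^{1/4}$. By (1) and (2), its first minimum $T$ satisfies $T\ll X^{1/8}$ and $T^{b-1}X^{1/4}\ll q$. So $T\le T_0$, where $T_0^b\ll qX^{-1/8}$.

A nonzero $g\in E_e$ vanishes on $O(q^{n-1}X^\epsilon\gcd(q,g))$ clusters of modulus $q$. The sum of $\gcd(q,g)$ over nonzero $g\in E_e[T_0]$ is $O(T_0^bX^\epsilon)$, and the lemma follows. $\square$

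## 6. Proofs of the main results

For a cluster $Z$ of modulus $q$, let $\Lambda(Z)\subset V_d(\mathbb Z)$ be the lattice of forms that vanish, together with their differentials, on $Z$. It has index $q^{n+1}$.

Suppose that $Z$ is round. Multiply two elements of $\Gamma(Z)[X^{1/4}]$ by a monomial of degree $d-2e$. The resulting forms lie in $\Lambda(Z)$ and span $V_d(\mathbb Q)$. Hence $\Lambda(Z)$ has a basis of height $O(X^{1/2})$, which we use to identify it with $\mathbb Z^N$.

Tile $\mathbb Z^N$ by cubes of side $R=\lfloor X^{1/4}\rfloor$. Each cube has diameter $O(X^{3/4})$ in $V_d(\mathbb R)$. So the cubes that meet $X\mathcal B$, and those contained in it, both account for
$$\bigl(1+O(X^{-1/4})\bigr)\operatorname{Vol}(X\mathcal B)\,q^{-n-1}\tag{8}$$
lattice points. A polynomial of bounded degree that is nonzero modulo $p$ vanishes modulo $p$ on a proportion $O(1/p+1/R)$ of any cube.

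**Proof of Theorem 5(a):** Let $P\in U(\mathbb F_p)$ be the node of some form $f_0$. The forms in $\mathcal W_p$ with node $P$ lie in the zero sets of two nonzero polynomials on $\Lambda(P)/p\Lambda(P)$.

The first is linear, because $\Lambda(P)\cap\mathfrak m_P^2$ has index $p$ in $\Lambda(P)$. The second is $\Delta/p$. It has integral coefficients, since $p>\deg\Delta$ and $p$ divides $\Delta$ on all of $\Lambda(P)$. It is nonzero modulo $p$, since $f_0$ reduces to a smooth point of $\{\Delta=0\}$, so that $p^2\nmid\Delta(f_0+pu)$ for some $u$.

There are $O(p^n)$ points $P$, so $\mathcal W_p$ has density $O(p^{-2})$. As $\mathcal W_p$ is periodic modulo $p^2$, the primes $M<p\le X^{1/4}$ contribute $O(X^N/M)$.

For $X^{1/4}<p\le Q$, the geometric sieve handles degenerate primes, and Theorem 5.1 handles skew nodes. By (8), the round nodes contribute
$$\ll\sum_{p\le Q}p^n\cdot\frac{X^N}{p^{n+1}}\cdot X^{-1/4}\ll X^{N-1/4+\epsilon}.\qquad\square$$

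**Proof of Theorem 5(b):** Let $Z$ be a cluster of modulus $q_1$, and let $q_0$ be squarefree and coprime to $q_1$. Let $\mathcal A(q_0,Z)$ be the set of $f\in\Lambda(Z)$ for which every prime of $q_0$ is degenerate and every prime of $q_1$ is nodal. The set of $f$ with $q\mid\Delta(f)$ is the disjoint union of these sets over $q_0q_1=q$. The density of $\mathcal A(q_0,Z)$ is $O(X^\epsilon q_0^{-2}q_1^{-n-1})$. Put $y=X^{1/20}$.

Consider first the terms with $q_0>y$ or with $Z$ skew. A form of height at most $X$ with $\Delta(f)\ne0$ lies in $O(X^\epsilon)$ of the sets $\mathcal A(q_0,Z)$. So by (4) and Theorem 5.1, these terms contribute $O(X^{N-\eta_n})$ to the counts. By Lemma 5.2 and the density bound, their densities sum to $O(X^{-\eta_n})$.

Now let $q_0\le y$, let $Z$ be round, and assume that $\mathcal A(q_0,Z)$ is nonempty. For each $p\mid q_1$, degeneracy then forces the vanishing of a polynomial of bounded degree that is nonzero on $\Lambda(Z)/p\Lambda(Z)$. Let $\chi_m$ be the indicator function of the forms for which all primes of $m$ are degenerate. On $\Lambda(Z)$, the indicator function of $\mathcal A(q_0,Z)$ is
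$$\chi_{q_0}\sum_{m\mid q_1}\mu(m)\chi_m.$$

Truncate the sum to $m\le y^2$. This changes it by $O(X^\epsilon)$, and only where $\chi_m=1$ for some divisor $m>y^2$ of $q_1$ that is either prime or at most $y^4$. Since $y^4\le R$, this happens on a proportion $O(X^\epsilon y^{-2})$ of any cube of side at least $R$. Each retained term has period at most $y^3$, so its mean on such a cube differs from its limiting mean by $O(y^3/R)=O(y^{-2})$.

Comparing with arbitrarily large cubes, we see that the proportion of any cube of side $R$ lying in $\mathcal A(q_0,Z)$ equals the density of this set in $\Lambda(Z)$, up to $O(X^\epsilon y^{-2})$. The forms with $\Delta(f)=0$ make up a proportion $O(1/R)$. By (8), the error in the count for $\mathcal A(q_0,Z)$ is $O(X^{N+\epsilon}y^{-2}q_1^{-n-1})$. Summing over $q_0\le y$, $q_1\le Q$, and $Z$ gives $O(X^{N+\epsilon}/y)$, as required. $\square$

**Proof of Theorems 1–3:** Since $\deg\Delta<(n+2)\delta d^n$, every form of height at most $X$ satisfies
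$$|\Delta(f)|\le Q^{C_n/3}.\tag{9}$$

Fix $M$. The forms whose section is regular above all $p\le M$ have density $\prod_{p\le M}\beta_d(p)$. Almost all forms satisfy $|\Delta(f)|^{1/C_n}>M$. So by (9) and Theorem 5(a), this set differs from the one in Theorem 1(a) by a set of upper density $O(1/M)$. Letting $M\to\infty$ gives the density $\beta_d$. Its limit is computed in the Appendix.

At most $C_n$ primes exceeding $|\Delta(f)|^{1/C_n}$ can divide a nonzero $\Delta(f)$. By the geometric sieve, for almost all $f$ these primes are all nodal. This proves Theorem 1(b).

If $k\ge C_n$ and $p^k\mid\Delta(f)\ne0$, then $p\le Q$ by (9), and $f\in\mathcal W_p$. Theorem 2 follows in the same way as Theorem 1(a).

The Lang–Weil estimate gives $\rho(p)=1/p+O(p^{-3/2})$. Apply the linear sieve [7] with level $Q$, supplied by Theorem 5(b), to the primes $p<Q^{1/3}$ with $\rho(p)<1$. It produces $\gg X^N/\log X$ forms whose discriminant has none of these prime factors. With (9), this proves Theorem 3.

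Finally, let $\mathcal X=\mathbb P^n_{\mathbb Z}$. Smooth hypersurfaces of every degree exist over every $\mathbb F_p$ [11, §11.4.6], so $\rho(p)<1$ for all $p$. Only finitely many degrees $d\ge2$ are not covered above. For these, Theorem 5 holds with $Q=X^{1/4}$ by counting in residue classes. This gives Theorems 2 and 3 for them after enlarging $C_n$. $\square$

**Proof of Theorem 4:** Small degrees are covered by [12], so we take $\mathcal X=\mathbb P^1_{\mathbb Z}$ and $d$ large. Choose a box $\mathcal B$ of binary forms having no nonreal roots (resp., exactly two nonreal roots).

By [3, Theorems 1 and 5], more than a fifth of the integral forms in $X\mathcal B$ have squarefree discriminant, and almost all forms are irreducible. For an irreducible form with squarefree discriminant, the splitting field is an $A_d$-extension of $\mathbb Q(\sqrt{\Delta(f)})$ that is unramified at the finite places [13]. By the choice of $\mathcal B$, it is also unramified at infinity.

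By Theorem 5(b) and the upper bound sieve, the proportion of forms whose discriminant has no prime factor in $[Q^\gamma,Q^{1/3}]$ is at most $C\gamma+o(1)$, with $C$ absolute. Fix an absolute $\gamma\in(0,1/3)$ with $C\gamma<1/10$. Using the geometric sieve and Theorem 5.1, we obtain $\gg X^N$ irreducible forms in $X\mathcal B$ such that:

- $\Delta(f)$ is squarefree and has a prime factor in $[Q^\gamma,Q]$;
- every such prime factor is nodal, with a round node.

By (8), a given prime $p$ in this range divides the discriminants of $O(X^N/p)$ of these forms. So any given discriminant occurs $O(X^NQ^{-\gamma})$ times, and there are $\gg Q^\gamma=X^{\gamma c_1d}$ distinct discriminants. Each is $O(X^{2d-2})$, which proves the theorem for large $d$ with $c=\gamma c_1/2$. $\square$

## Appendix A. The limit of the densities $\beta_d$

For completeness we include this computation, which follows the method of Poonen [17]. Implied constants here depend only on $\mathcal X$.

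**Proposition A.1.** *We have $\beta_d\to\zeta_{\mathcal X}(n+2)^{-1}$ as $d\to\infty$.*

**Proof:** First fix $p$. For finitely many closed points $P$ and large $d$, the conditions $f\in\mathfrak m_P^2$ are independent, with densities $(\#\mathbb F_P)^{-(n+2)}$, where $\mathbb F_P$ is the residue field.

Stratify the reduced fiber above $p$ into smooth pieces. A non-regular point is a singular point of the section of its piece. By [17, Lemmas 2.4 and 2.6], the upper density, as $d\to\infty$, of forms having such a point of degree at least $j$ tends to $0$ as $j\to\infty$. Hence
$$\beta_d(p)\to\prod_{P\mid p}\bigl(1-(\#\mathbb F_P)^{-(n+2)}\bigr).$$

It remains to show that $1-\beta_d(p)\ll p^{-2}$, uniformly for large $p$ and $d$. Call a closed point *low* if its degree $j$ is at most $d/(n+2)$, and *high* otherwise. We use the argument for (3), with lengths in place of dimensions. It shows that $V_d(\mathbb Z)$ surjects onto $\mathcal O_{\mathcal X,P}/\mathfrak m_P^2$ when $P$ is low. It also shows that a random form of degree $d$ or $d-1$ takes a prescribed value at a high point with probability at most $p^{-d/(n+2)}$.

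The low points contribute $\ll\sum_jp^{nj}p^{-(n+2)j}\ll p^{-2}$. If the section modulo $p$ has finitely many singular points, there are $O(d^n)$ of them. Replacing $f$ by $f+pu$ with $u$ random shows that the high ones contribute $\ll d^np^{-d/(n+2)}\ll p^{-2}$.

To treat infinite singular loci, fix a flag $\mathcal X=\mathcal X_n\supset\dots\supset\mathcal X_0$ of linear sections that are smooth modulo all large primes. Let $i\ge1$ be least such that the section of $\mathcal X_i$ modulo $p$ has infinite singular locus. This locus meets the hyperplane section $\mathcal X_{i-1}=\{\ell=0\}$ at a point $P$, which is one of the $O(d^n)$ singular points of the section of $\mathcal X_{i-1}$.

Low points $P$ contribute $\ll\sum_jp^{(i-1)j}p^{-(i+1)j}\ll p^{-2}$. Replacing $f$ by $f+\ell u$ with $u$ random shows that high points contribute $\ll d^np^{-d/(n+2)}\ll p^{-2}$. $\square$
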